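\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath, amsthm, amssymb, booktabs}
\usepackage{mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\mmod}[1]{\,\,(\text{mod}\,\,#1)}
\DeclareMathOperator*{\Av}{\mathbb E}
\def\calA{{\mathscr A}} \def\calB{{\mathscr B}} \def\calD{{\mathscr D}}
\def\calM{{\mathscr M}} \def\calP{{\mathscr P}} \def\calR{{\mathscr R}}
\def\eps{\varepsilon}
\def\dd{\,\mathrm d}
\def\le{\leqslant} \def\ge{\geqslant}

\begin{document}
\title[Sums of thirty-two eighth powers]{Partitio Numerorum:\\ sums of thirty-two eighth powers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11P05, 11P55, 11L15}
\keywords{Waring's problem, smooth Weyl sums, large values, Hardy--Littlewood method.}

\begin{abstract}
We prove that every large natural number is the sum of $32$ positive eighth powers. Since $31$ do not suffice, this determines the value $G(8)=32$ in Waring's problem. The same method gives $G(6)\le 22$, $G(7)\le 27$, $G(9)\le 37$ and $G(10)\le 43$.
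\end{abstract}
\maketitle

\section{Introduction}
The central question of the \emph{Partitio Numerorum} papers on Waring's problem is the determination of $G(k)$. This is the least $s$ such that every large natural number is a sum of at most $s$ positive $k$-th powers. Hardy and Littlewood \cite{HL} analysed the congruences associated with the equation
\begin{equation}\label{1.1}
n=x_1^k+\ldots+x_s^k,
\end{equation}
and found them most restrictive when $k\ge 4$ is a power of $2$. In this case an odd $k$-th power is congruent to $1$ modulo $4k$. For example, if $32\mid n$ and $n$ is a sum of at most $31$ eighth powers, then all of these are even, and so $256\mid n$. Thus $G(8)\ge 32$. One expects that $G(k)=4k$ for all such $k$. Davenport \cite{Dav} proved in 1939 that $G(4)=16$. His theorem and the classical result $G(2)=4$ are the only evaluations of $G(k)$, with $k\ge 2$, that we know of in the literature.

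For eighth powers there has been a long sequence of upper bounds. The theory of smooth Weyl sums, created by Vaughan \cite{V89} and Wooley \cite{W92}, led to $G(8)\le 42$ in \cite{VW3} and to $G(8)\le 39$ in \cite{W16}. For large $k$ it led to the bound $G(k)\le \lceil k(\log k+4.20032)\rceil$ of Br\"udern and Wooley \cite{BW2}. Very recently, Chow and Dietmann \cite{CD} introduced a method of factors and fibres, and proved that $G(k)\ll k$. Davidson \cite{Da} refined their method, and among his results is the bound $G(8)\le 38$. Davidson and Wooley \cite{DW} have since reached $G(8)\le 33$. Our first theorem closes the remaining gap.

\begin{theorem}\label{thm1.1}
Every sufficiently large natural number is the sum of $32$ positive eighth powers. Consequently, one has $G(8)=32$.
\end{theorem}

The argument also applies to the neighbouring exponents.

\begin{theorem}\label{thm1.2}
Let $6\le k\le 10$, and let $s(k)$ be as in Table \ref{tab1}. Then every sufficiently large natural number is the sum of $s(k)$ positive $k$-th powers. In particular, one has $G(k)\le s(k)$.
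\end{theorem}

\begin{table}[h]
\begin{center}
\begin{tabular}{cccccc}
\toprule
$k$ & $6$ & $7$ & $8$ & $9$ & $10$\\
$s(k)$ & $22$ & $27$ & $32$ & $37$ & $43$\\
earlier bound & $24$ & $30$ & $33$ & $44$ & $50$\\
\bottomrule
\end{tabular}\\[6pt]
\end{center}
\caption{Upper bounds for $G(k)$.}\label{tab1}
\end{table}

The last row of the table lists the smallest earlier bounds known to us. They are taken from \cite{VW2} when $k=6$, and from \cite{Da,DW} otherwise.

Like the technique of pruning by size of Br\"udern and Wooley \cite{BW}, our proof is concerned with the set on which a smooth Weyl sum has a prescribed size. Normalise the sum to have maximum $1$, and let $V$ be the set where its modulus is about $\lambda$. Removing a factor $m\approx M$ from the variable of summation replaces $\alpha$ by $m^k\alpha$. The price of this step is the number of points of $V$ in a fibre of the map $\alpha\mapsto m^k\alpha$. Chow and Dietmann show, for suitable $M$, that each fibre contains $O(\lambda^{-2})$ such points. They use a Gram matrix, in the manner of Hal\'asz and Montgomery \cite{Mo}.

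Through a given point of $V$, however, there pass about $M$ fibres, one for each $m$. If $M$ is somewhat smaller, then the same bound holds for the \emph{union} of these fibres. A typical fibre ought therefore to contain only about $1+\lambda^{-2}/M$ points. For prime $m$ this is clear, since two fibres meet only in the given point. But the strongest mean value estimates, those of Vaughan and Wooley \cite{VW1,VW4}, require all prime factors of the variables to be very small. Then the moduli $m$ share factors, the fibres overlap, and the saving may disappear.

Our main innovation, Lemma \ref{lemma5.1}, recovers the full saving for smooth moduli. We join two points of $V$ when their difference has denominator dividing $p^k$, for one of our small primes $p$. Points with few neighbours are pruned one at a time. For these, a single prime can be removed from the variable at no cost. In what remains every point has many neighbours. By following paths in this graph we show that overlapping fibres would produce too many large values.

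We have borrowed several ideas. The use of products of primes from disjoint intervals, and the inductive treatment of points where one subsum dominates, come from \cite{CD}. The formulation as a recurrence for moments, and the use of van der Corput's method for the entries of the Gram matrix, come from \cite{Da}. The bound $G(8)\le 33$ rests on a two-modulus estimate due to Wooley. Of the revised version of \cite{DW} containing it we have seen only the abstract. Its description suggests that it also compares different moduli, and we claim no priority for that idea. No result of \cite{CD,Da,DW} is used in our proofs.

Our saving is a factor $M$ on fibres with about $M^k$ points, so its effect diminishes as $k$ grows. In particular, we do not determine $G(16)$.

In Section 2 we define the exponential sums and import the known mean values. Section 3 treats sums with a rational argument, and these are applied in Section 4 to count large values. The pruning of the fibres occupies Section 5, and yields new mean values in Section 6. Section 7 supplies the pointwise estimates for the circle method, and the theorems are proved in Section 8.

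\section{Products of primes and their means}
Fix an integer $k\ge 6$. Let $J$ be a natural number, and let $R$ be a natural number that is large in terms of all other parameters. Implicit constants may depend on $k$, on $J$, on the orders of the moments and on the exponents $\Delta$, $\delta$, $\eps$ that occur, but never on $R$. Any estimate involving $\eps$ is asserted for each $\eps>0$. We write $e(z)=\mathrm e^{2\pi iz}$, and use $\Av$ for the arithmetic mean over a finite set.

For $1\le i\le J$, let $\calP_i$ be the set of primes in $(2^{i-1}R,2^iR]$. When $S\subset\{1,\ldots,J\}$, put
\[
\calM_S=\Bigl\{\prod_{i\in S}p_i: p_i\in\calP_i\Bigr\},\qquad
\calA_S=\{my: m\in\calM_S,\ 1\le y\le R\},
\]
where $\calM_\emptyset=\{1\}$. An element of $\calA_S$ determines $y$ and the primes $p_i$. By Chebyshev's estimates,
\begin{equation}\label{2.1}
|\calM_S|\asymp (R/\log R)^{|S|},\qquad |\calA_S|=R|\calM_S|.
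\end{equation}
Moreover, each $m\in\calM_S$ satisfies $R^{|S|}\le m\le 2^{J^2}R^{|S|}$. We work with the normalised sums
\[
f_S(\alpha)=\Av_{x\in\calA_S}e(\alpha x^k).
\]
If $U\subset S$ and $m\in\calM_U$, then the multiples of $m$ contribute exactly $|\calM_U|^{-1}f_{S\setminus U}(m^k\alpha)$ to $f_S(\alpha)$. Hence
\begin{equation}\label{2.2}
f_S(\alpha)=\Av_{m\in\calM_U}f_{S\setminus U}(m^k\alpha).
\end{equation}

For real $t\ge 2$, define
\[
K_t(S)=R^{k|S|}\int_0^1|f_S(\alpha)|^t\dd\alpha.
\]
Trivially $K_t(S)\le R^{k|S|}$. We call a number $\Delta\ge 0$ \emph{attainable for $t$} if, for each $\delta>0$, there is a number $C\ge 0$, independent of $J$, such that for all $J$ and all $S\subset\{1,\ldots,J\}$ one has
\begin{equation}\label{2.3}
K_t(S)\ll R^{(\Delta+\delta)|S|+C}.
\end{equation}
Any number exceeding an attainable one is also attainable.

Let $\mathscr S(X,Y)$ be the set of natural numbers up to $X$ with no prime factor exceeding $Y$. As in \cite{BW}, the exponent $\Delta$ is \emph{admissible} for $t$ if for each $\delta>0$ there is an $\eta>0$ such that, uniformly for $1\le Y\le X^\eta$,
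\begin{equation}\label{2.4}
\int_0^1\Bigl|\sum_{x\in\mathscr S(X,Y)}e(\alpha x^k)\Bigr|^t\dd\alpha\ll X^{t-k+\Delta+\delta}.
\end{equation}
We require one such exponent for each $k$. By the work of Vaughan and Wooley \cite{VW1,VW4}, as recorded in \cite[Table 2]{BW}, the exponent $\Delta$ is admissible for $t$ when $(k,t,\Delta)$ is one of
\begin{equation}\label{2.5}
\begin{gathered}
(6,14,0.8516),\quad (7,18,0.8470),\quad (8,24,0.6562),\\
(9,26,0.8960),\quad (10,30,0.9304).
\end{gathered}
\end{equation}

\begin{lemma}\label{lemma2.1}
Let $t$ be an even natural number, and let $\Delta\ge 0$ be admissible for $t$. Then $\Delta$ is attainable for $t$.
\end{lemma}

\begin{proof}
Given $\delta$, choose $\eta$ as in \eqref{2.4}, and write $j=|S|$. If $j<2/\eta$, then $K_t(S)\le R^{2k/\eta}$. Otherwise put $X=2^{J^2}R^{j+1}$. Since $2^JR\le R^2\le X^\eta$, we have $\calA_S\subset\mathscr S(X,X^\eta)$. An even moment counts the solutions of a Diophantine equation, and this count can only increase when the set of variables is enlarged. Hence, by \eqref{2.1} and \eqref{2.4},
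\[
K_t(S)\ll R^{kj}|\calA_S|^{-t}X^{t-k+\Delta+\delta}\ll R^{(\Delta+\delta)(j+1)}.
\]
Thus \eqref{2.3} holds with $C=\Delta+\delta+2k/\eta$.
\end{proof}

\section{Sums with a rational argument}
In this section $D$ denotes a square-free product of at most $2J$ primes from $\calP_1\cup\ldots\cup\calP_J$. Thus $D^k$ has $O(1)$ divisors. We say that a polynomial $\Psi\in\mathbb Z[x]$ is \emph{monomial at $p$} if it is congruent modulo $p$, coefficient by coefficient, to $cx^\nu$, where $p\nmid c$ and $\nu\in\{k-1,k\}$.

\begin{lemma}\label{lemma3.1}
Let $p>k$ be prime, and let $\Psi$ be monomial at $p$. Then, for $h\ge 1$ and $b\in\mathbb Z$,
\[
\Bigl|\sum_{\substack{x=1\\ p\nmid x}}^{p^h}e\bigl((\Psi(x)+bx)/p^h\bigr)\Bigr|\le kp^{h/2}.
\]
When $h\ge 2$ and $b=0$, the sum vanishes.
\end{lemma}

\begin{proof}
When $h=1$, Weil's theorem \cite{Weil} gives the bound $(\nu-1)\sqrt p+1$. Let $h\ge 2$ and $g=\lfloor h/2\rfloor$. Replace $x$ by $x+p^{h-g}v$ and average over $v$ modulo $p^g$. This restricts the sum to those $x$ with
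\[
\Psi'(x)+b\equiv 0\mmod{p^g}.
\]
For $p\nmid x$, neither $\Psi'(x)$ nor $\Psi''(x)$ is divisible by $p$. Hence there is no solution when $b=0$. In general, Hensel's lemma shows that the solutions fill at most $\nu-1$ classes $x_0$ modulo $p^g$. If $h=2g$, each class contains $p^{h/2}$ terms. If $h=2g+1$, put $x=x_0+p^gw$. The sum over $w$ is then $p^g$ times a quadratic Gauss sum modulo $p$, and so has modulus $p^{h/2}$.
\end{proof}

\begin{lemma}\label{lemma3.2}
Let $q\mid D^k$, and suppose that $\Psi$ is monomial at every prime dividing $q$. Let $\mu$ be the mean value of the periodic function $1_{(x,D)=1}e(\Psi(x)/q)$. Then $\mu\ll q^{-1/2}$, and for $Z\ge 0$ one has
\[
\sum_{\substack{1\le x\le Z\\ (x,D)=1}}e(\Psi(x)/q)=\mu Z+O(q^{1/2}\log R).
\]
\end{lemma}

\begin{proof}
Suppose first that every prime factor of $D$ divides $q$. By Lemma \ref{lemma3.1} and the Chinese remainder theorem, all the sums of $e((\Psi(x)+bx)/q)$ over reduced residues modulo $q$ are $O(q^{1/2})$. Both assertions follow by completing the sum.

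In general, remove the condition of coprimality to the other prime factors of $D$ by inclusion and exclusion. This leads to $O(1)$ sums of the previous kind, with $\Psi(dx)$ and $Z/d$ in place of $\Psi(x)$ and $Z$, where $d\mid D$ and $(d,q)=1$. On letting $Z\to\infty$, one sees that the resulting coefficient of $Z$ is $\mu$.
\end{proof}

For larger moduli we use one step of the $q$-analogue of van der Corput's method, for which compare \cite{HB} and \cite{Da}.

\begin{lemma}\label{lemma3.3}
Let $X\ge D^2$, and let $r$ be a rational number whose denominator divides $D^k$. Let $\mu$ be the mean value of $1_{(x,D)=1}e(rx^k)$. Then
\[
\sum_{\substack{1\le x\le X\\ (x,D)=1}}e(rx^k)=\mu X+O(X^{1/2}D^{k/6}R).
\]
\end{lemma}

\begin{proof}
Write $r=a/q$ in lowest terms. If $q\le X^{3/2}$, then $q^{1/2}\le X^{1/2}q^{1/6}$, and Lemma \ref{lemma3.2} suffices. Suppose then that $q>X^{3/2}$. Now $\mu X\ll X^{1/4}$. By inclusion and exclusion as before, it is enough to show that
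\[
\Sigma=\sum_{\substack{1\le x\le Z\\ (x,q)=1}}e(ax^k/q)\ll X^{1/2}q^{1/6}R
\]
whenever $(a,q)=1$ and $Z\le X$.

The radical of $q$ is at most $D\le X^{1/2}<q^{1/3}$. Starting from this radical and adjoining one prime factor at a time, we find a divisor $B$ of $q$, with the same prime factors as $q$, such that $q^{1/3}\le B\ll Rq^{1/3}$. Put $q_0=q/B$. Sort $x$ into classes modulo $B$ and apply Cauchy's inequality. This gives
\[
|\Sigma|^2\le BX+2B\sum_{1\le h\le X/B}\Bigl|\sum_{\substack{1\le x\le Z-Bh\\ (x,q)=1}}e\bigl(ah\Psi_h(x)/q_0\bigr)\Bigr|,
\]
where $\Psi_h(x)=((x+Bh)^k-x^k)/(Bh)$. Modulo each prime dividing $q$, this polynomial is congruent to $kx^{k-1}$. Reduce the fraction $ah/q_0$ to lowest terms. Lemma \ref{lemma3.2} then shows the inner sum to be
\[
\ll X(h,q_0)^{1/2}q_0^{-1/2}+q_0^{1/2}\log R.
\]
Since $q_0$ has $O(1)$ divisors, we have $\sum_{h\le H}(h,q_0)\ll H$. Therefore
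\[
|\Sigma|^2\ll BX+X^2q_0^{-1/2}+Xq_0^{1/2}\log R.
\]
Here $q^{2/3}/R\ll q_0\le q^{2/3}$ and $X<q^{2/3}$, so each term is $O(Xq^{1/3}R)$.
\end{proof}

\section{Large values}
Throughout this section and the next, we fix sets $T\subset S\subset\{1,\ldots,J\}$ with
\[
|S|=j,\qquad |T|=l,\qquad 1\le l\le j/4,
\]
and we put
\begin{equation}\label{4.1}
\Lambda=R^{1+kl/6-j/4}.
\end{equation}
Let $\calD$ be the set of square-free products of at most $l$ primes from $\bigcup_{i\in T}\calP_i$, the number $1$ included. Several of these primes may lie in the same set $\calP_i$. Let $\calR$ be the set of $r\in\mathbb Q/\mathbb Z$ whose denominator divides $d^k$ for some $d\in\calD$. We write $d(r)$ for the radical of the denominator of $r$. There is then a unique decomposition
\begin{equation}\label{4.2}
r=\sum_{p\mid d(r)}r_p
\end{equation}
in $\mathbb Q/\mathbb Z$, in which $r_p\ne 0$ and $p^kr_p=0$. The set $\alpha+\calR$ contains the fibres through $\alpha$ of all the maps $\beta\mapsto d^k\beta$ with $d\in\calD$.

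We first set aside the points at which $f_S$ is dominated by a subsum, or by its value at a related point. Call $\alpha\in\mathbb R/\mathbb Z$ \emph{regular} if
\begin{equation}\label{4.3}
d^{-1/2}|\calM_U|^{-1}\bigl|f_{S\setminus U}\bigl(m^k(\alpha+b/d)\bigr)\bigr|\le (6k)^{-l}|f_S(\alpha)|
\end{equation}
for all $U\subset T$, $m\in\calM_U$, $d\in\calD$ and $b\in\mathbb Z$ with $md>1$. Let $\mathfrak E$ be the set of points that are not regular.

\begin{lemma}\label{lemma4.1}
Let $s\ge k+2$ be real. Then
\[
R^{kj}\int_{\mathfrak E}|f_S(\alpha)|^s\dd\alpha\ll R^{-2}K_s(S)+\max_{S'\subsetneq S}K_s(S').
\]
\end{lemma}

\begin{proof}
At each point of $\mathfrak E$ one of the inequalities \eqref{4.3} fails. Take $s$-th powers, sum over $U$, $m$, $d$ and $b$ modulo $d$, and integrate. The maps $\alpha\mapsto m^k(\alpha+b/d)$ preserve measure, and so
\[
\int_{\mathfrak E}|f_S|^s\dd\alpha\ll\sum_{(U,d)\ne(\emptyset,1)}d^{1-s/2}|\calM_U|^{1-s}\int_0^1|f_{S\setminus U}|^s\dd\alpha.
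\]
Every $d\in\calD$ other than $1$ exceeds $R$, and $s\ge 8$. The sum of $d^{1-s/2}$ over these $d$ is therefore $O(R^{-2})$. Also $|\calM_U|^{1-s}\ll R^{-k|U|}$, by \eqref{2.1}. The terms with $U=\emptyset$ now give the first term in the lemma, and the others give the second.
\end{proof}

\begin{lemma}\label{lemma4.2}
Let $\lambda\ge\Lambda$ and $\alpha\in\mathbb R/\mathbb Z$. Then the number of regular points $\beta\in\alpha+\calR$ with $|f_S(\beta)|\ge\lambda$ is $O(R^\eps\lambda^{-2})$.
\end{lemma}

\begin{proof}
For $r\in\calR$ and $p\mid d(r)$, let $\mu(r_p)$ be the mean value of $1_{p\nmid x}e(r_px^k)$. By Lemma \ref{lemma3.1}, it vanishes unless $r_p$ has denominator exactly $p$, and in any case $|\mu(r_p)|\le kp^{-1/2}$. Put
\[
u_r(x)=1_{(x,d(r))=1}e(rx^k),\qquad
v_r(x)=\prod_{p\mid d(r)}\bigl(1_{p\nmid x}e(r_px^k)-\mu(r_p)\bigr).
\]

We claim that when $\alpha+r$ is regular, one has
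\begin{equation}\label{4.4}
\Bigl|\Av_{x\in\calA_S}e(\alpha x^k)v_r(x)\Bigr|\ge\tfrac12|f_S(\alpha+r)|.
\end{equation}
If $p\mid x$, then $e(r_px^k)=1$. Hence
\[
v_r(x)=e(rx^k)\prod_{p\mid d(r)}\bigl(1-1_{p\mid x}-\mu(r_p)e(-r_px^k)\bigr).
\]
Multiply out the product. The term $1$ contributes $f_S(\alpha+r)$ to the mean in \eqref{4.4}. There are fewer than $3^l$ other terms. In such a term, let $m$ be the product of the primes at which the second summand is chosen, and $d$ the product of those at which the third is chosen. The contribution vanishes unless $m\in\calM_U$ for some $U\subset T$, and $-\sum_{p\mid d}r_p=b/d$ for some integer $b$. In that case its modulus is at most
\[
k^ld^{-1/2}|\calM_U|^{-1}\bigl|f_{S\setminus U}\bigl(m^k(\alpha+r+b/d)\bigr)\bigr|\le 6^{-l}|f_S(\alpha+r)|,
\]
by \eqref{4.3}. This proves \eqref{4.4}.

Next we show that the functions $v_r$ are almost orthogonal. For a periodic function $v$, let $\|v\|^2$ be the mean value of $|v|^2$. Each factor in the definition of $v_r$ has mean zero and depends only on $x$ modulo $p^k$. By the Chinese remainder theorem, therefore, $v_r$ and $v_{r'}$ are orthogonal when $d(r)\ne d(r')$. Now fix $d$, and let $\Pi_p$ be the operator that averages a function on $\mathbb Z/d^k\mathbb Z$ over its coordinate modulo $p^k$. Then $\prod_{p\mid d}(1-\Pi_p)$ is an orthogonal projection, and it maps $u_r$ to $v_r$ whenever $d(r)=d$. A reduced residue modulo $d^k$ has at most $k^l$ roots of order $k$. Hence, for any complex numbers $c_r$,
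\[
\Bigl\|\sum_{d(r)=d}c_rv_r\Bigr\|^2\le\Bigl\|\sum_{d(r)=d}c_ru_r\Bigr\|^2
\le\frac{k^l}{d^k}\sum_{y=1}^{d^k}\Bigl|\sum_{d(r)=d}c_re(ry)\Bigr|^2=k^l\sum_{d(r)=d}|c_r|^2.
\]
Summing over $d$, we obtain
\begin{equation}\label{4.5}
\Bigl\|\sum_{r\in\calR}c_rv_r\Bigr\|^2\le k^l\sum_{r\in\calR}|c_r|^2.
\end{equation}

Put $X=2^{J^2}R^{j+1}$, so that $\calA_S\subset[1,X]$. The product $v_r\overline{v_{r'}}$ is a linear combination, with bounded coefficients, of at most $4^l$ functions of the kind treated in Lemma \ref{lemma3.3}. In each of them $D$ divides $d(r)d(r')$. Thus $D\ll R^{2l}\le R^{j/2}$, and so $D^2\le X$. By that lemma and \eqref{4.1}, the sum of $v_r\overline{v_{r'}}$ over $[1,X]$ differs from $X$ times its mean value by
\begin{equation}\label{4.6}
\ll X^{1/2}R^{1+kl/3}\le X\Lambda^2R^{-3/2}.
\end{equation}

Let $N$ be the number of points $\alpha+r$ counted in the lemma. By \eqref{4.4}, there are numbers $c_r$ of modulus $1$, one for each of these $r$, such that
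\[
\tfrac12N\lambda\le\Av_{x\in\calA_S}e(\alpha x^k)\sum_rc_rv_r(x).
\]
Apply Cauchy's inequality, and extend the sum to all $x\le X$. By \eqref{2.1}, \eqref{4.5} and \eqref{4.6},
\[
N^2\lambda^2\ll|\calA_S|^{-1}\sum_{x\le X}\Bigl|\sum_rc_rv_r(x)\Bigr|^2\ll R^\eps\bigl(N+N^2\Lambda^2R^{-3/2}\bigr).
\]
Since $\lambda\ge\Lambda$, the last term may be absorbed on the left, and the lemma follows.
\end{proof}

\section{Pruning the fibres}
Lemma \ref{lemma4.2} bounds the number of large values on the union of the fibres through a point. We now turn this into a saving on a typical fibre. Fix an index $i\in T$, and write $\calP=\calP_i$. For $V\subset\mathbb R/\mathbb Z$, let $m^kV$ denote the set $\{m^k\alpha:\alpha\in V\}$, whose elements are counted without multiplicity.

\begin{lemma}\label{lemma5.1}
Let $V$ be a finite set of regular points, and suppose that $|V\cap(\alpha+\calR)|\le W$ for all $\alpha\in V$. Then $V$ has a partition into sets $V_1$ and $V_2$ such that, for every real $t\ge 2$,
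\begin{align}
\sum_{\alpha\in V_1}|f_S(\alpha)|^t&\ll(\log R)\Av_{p\in\calP}\sum_{\beta\in p^kV}|f_{S\setminus\{i\}}(\beta)|^t,\label{5.1}\\
\sum_{\alpha\in V_2}|f_S(\alpha)|^t&\ll\frac W{|\calM_T|}\Av_{m\in\calM_T}\sum_{\beta\in m^kV}|f_{S\setminus T}(\beta)|^t.\label{5.2}
\end{align}
The implicit constants are independent of $V$ and $W$.
\end{lemma}

\begin{proof}
For $\alpha\in A\subset V$, let $N_A(\alpha,m)$ be the number of $\alpha'\in A$ with $m^k\alpha'=m^k\alpha$. Then $1\le N_A(\alpha,m)\le m^k$. We say that $\alpha$ is \emph{sparse in $A$} if there is a set $\calB\subset\calP$, with $|\calB|\le l$, such that
\begin{equation}\label{5.3}
\sum_{p\in\calP\setminus\calB}\bigl(N_A(\alpha,p)-1\bigr)\le|\calP|.
\end{equation}
Put $A_1=V$. If some point $\alpha_\nu$ is sparse in $A_\nu$, put $A_{\nu+1}=A_\nu\setminus\{\alpha_\nu\}$, and continue for as long as possible. Let $V_1$ be the set of points removed, and $V_2$ the set of those that remain. Then no point is sparse in $V_2$.

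We shall twice use the following inequality. If $a_m\ge 0$ and $N_m>0$, then by the inequalities of H\"older and Cauchy,
\begin{equation}\label{5.4}
\Bigl(\Av_ma_m\Bigr)^t\le\Bigl(\Av_ma_m^{t/2}\Bigr)^2\le\Bigl(\Av_mN_m\Bigr)\Bigl(\Av_m\frac{a_m^t}{N_m}\Bigr).
\end{equation}

Consider a point $\alpha_\nu\in V_1$, and let $\calB$ be the set that shows it to be sparse in $A_\nu$. Apply \eqref{2.2} with $U=\{i\}$. By \eqref{4.3} with $d=1$, the primes in $\calB$ contribute at most $l(6k)^{-l}|f_S(\alpha_\nu)|\le\frac12|f_S(\alpha_\nu)|$. For these primes take $a_p=0$ and $N_p=1$. For the others take $a_p=|f_{S\setminus\{i\}}(p^k\alpha_\nu)|$ and $N_p=N_{A_\nu}(\alpha_\nu,p)$. By \eqref{5.3} the mean of $N_p$ is at most $2$, and so \eqref{5.4} gives
\[
|f_S(\alpha_\nu)|^t\ll\Av_{p\in\calP}\frac{|f_{S\setminus\{i\}}(p^k\alpha_\nu)|^t}{N_{A_\nu}(\alpha_\nu,p)}.
\]
Fix $p$ and $\beta$. As $\nu$ runs through the indices with $p^k\alpha_\nu=\beta$, the integers $N_{A_\nu}(\alpha_\nu,p)$ strictly decrease, and they lie in $[1,p^k]$. The sum of their reciprocals is thus $O(\log R)$. Summing over $\nu$, we obtain \eqref{5.1}.

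Now let $\alpha\in V_2$. For $U\subset T$, let $n_U$ be the number of $r\in\calR$ with $d(r)\in\calM_U$ and $\alpha+r\in V_2$. If $r\in\calR$ and $m\in\calM_T$, then $m^kr=0$ precisely when $d(r)\mid m$. Hence
\begin{equation}\label{5.5}
\sum_{m\in\calM_T}N_{V_2}(\alpha,m)=\sum_{U\subset T}n_U|\calM_{T\setminus U}|\ll\sum_{U\subset T}n_U|\calP|^{l-|U|}.
\end{equation}

We bound each term on the right by counting paths. Suppose that $r\in\calR$, that $\alpha+r\in V_2$, and that $d(r)$ has fewer than $l$ prime factors. The point $\alpha+r$ is not sparse in $V_2$. In particular, \eqref{5.3} fails for this point when $\calB$ consists of the primes in $\calP$ dividing $d(r)$. There are consequently more than $|\calP|$ pairs $(p,\rho)$ with
\[
p\in\calP,\quad p\nmid d(r),\quad \rho\ne 0,\quad p^k\rho=0,\quad \alpha+r+\rho\in V_2.
\]
For each of them $r+\rho\in\calR$ and $d(r+\rho)=pd(r)$. Start from any of the $n_U$ values of $r$ counted above, and take $l-|U|$ such steps. This produces at least $n_U|\calP|^{l-|U|}$ paths, all ending in $V\cap(\alpha+\calR)$. By the uniqueness of \eqref{4.2}, a path is determined by its end point $\alpha+r'$ and the ordered list of the primes used. These are distinct prime factors of $d(r')$, so at most $l!$ paths share an end point. It follows that
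\[
n_U|\calP|^{l-|U|}\le l!\,W.
\]

By \eqref{5.5}, the mean of $N_{V_2}(\alpha,m)$ over $m\in\calM_T$ is therefore $O(W/|\calM_T|)$. From \eqref{2.2} and \eqref{5.4} we deduce that
\[
|f_S(\alpha)|^t\ll\frac W{|\calM_T|}\Av_{m\in\calM_T}\frac{|f_{S\setminus T}(m^k\alpha)|^t}{N_{V_2}(\alpha,m)}.
\]
For fixed $m$ and $\beta$, the sum of $1/N_{V_2}(\alpha,m)$ over the $\alpha\in V_2$ with $m^k\alpha=\beta$ is at most $1$. Summing over $\alpha\in V_2$, we arrive at \eqref{5.2}.
\end{proof}

\begin{lemma}\label{lemma5.2}
Let $t\ge k+2$ and $0<\tau\le 2$, and put $s=t+\tau$. Then
\[
K_s(S)\ll\Lambda^\tau K_t(S)+R^{\eps-l}\Lambda^{\tau-2}K_t(S\setminus T)+R^\eps\max_{S'\subsetneq S}K_s(S').
\]
\end{lemma}

\begin{proof}
The points with $|f_S(\alpha)|<\Lambda$ contribute at most $\Lambda^\tau K_t(S)$ to $K_s(S)$. The set $\mathfrak E$ is handled by Lemma \ref{lemma4.1}, the term $R^{-2}K_s(S)$ being absorbed on the left. The remaining points are covered by $O(\log R)$ sets
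\[
\mathfrak V=\{\alpha\notin\mathfrak E:\lambda\le|f_S(\alpha)|<2\lambda\},
\]
with $\Lambda\le\lambda\le 1$.

Let $L$ be the product of $p^k$ over all primes $p\in\calD$, and let $\Gamma$ be the subgroup of $\mathbb R/\mathbb Z$ of order $L$. For $\gamma\in\mathbb R/\mathbb Z$, apply Lemma \ref{lemma5.1} to $V=\mathfrak V\cap(\gamma+\Gamma)$. By Lemma \ref{lemma4.2} we may take $W\ll R^\eps\lambda^{-2}$. We use \eqref{5.1} with exponent $s$. On $V_2$ we have $|f_S|^s\ll\lambda^\tau|f_S|^t$, and we use \eqref{5.2} with exponent $t$. When $m^k\mid L$, multiplication by $m^k$ is exactly $m^k$-to-one on $\gamma+\Gamma$. Hence
\begin{align*}
\sum_{\alpha\in\mathfrak V\cap(\gamma+\Gamma)}|f_S(\alpha)|^s\ll{}&R^{\eps-k}\Av_{p\in\calP}\sum_{\alpha\in\gamma+\Gamma}|f_{S\setminus\{i\}}(p^k\alpha)|^s\\
&+R^{\eps-l-kl}\lambda^{\tau-2}\Av_{m\in\calM_T}\sum_{\alpha\in\gamma+\Gamma}|f_{S\setminus T}(m^k\alpha)|^t.
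\end{align*}
Integrate over $\gamma$ and multiply by $R^{kj}/L$. This yields
\[
R^{kj}\int_{\mathfrak V}|f_S|^s\dd\alpha\ll R^\eps K_s(S\setminus\{i\})+R^{\eps-l}\lambda^{\tau-2}K_t(S\setminus T).
\]
Since $\lambda^{\tau-2}\le\Lambda^{\tau-2}$, the lemma follows.
\end{proof}

\section{New exponents}
The factor $R^{-l}$ in Lemma \ref{lemma5.2} is the saving described in the introduction. Because of it, the exponents decrease at a rate that stays bounded away from zero. Define
\[
z(\Delta)=\frac{3(1+\Delta)}{4(k+3+3\Delta)}.
\]

\begin{lemma}\label{lemma6.1}
Let $t\ge k+2$ and $0<\tau\le 2$. If $\Delta$ is attainable for $t$, then $\max\{0,\Delta-\tau z(\Delta)\}$ is attainable for $t+\tau$.
\end{lemma}

\begin{proof}
Write $s=t+\tau$, $z=z(\Delta)$ and $\Delta'=\max\{0,\Delta-\tau z\}$. Put $\theta=3/(2k+6+6\Delta)$. Then $\theta\le 1/6$, and
\begin{equation}\label{6.1}
2z=\theta(1+\Delta),\qquad z=\tfrac14-\tfrac16k\theta.
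\end{equation}
Let $\delta>0$, and choose $C$ as in \eqref{2.3}. The number $C'=C+k+\Delta+k/\theta$ is independent of $J$. We show by induction on $j=|S|$ that
\begin{equation}\label{6.2}
K_s(S)\ll R^{(\Delta'+\delta)j+C'}.
\end{equation}

When $j<1/\theta$, this follows from the trivial bound. Otherwise take $l=\lfloor\theta j\rfloor$, and let $T$ be any subset of $S$ with $l$ elements. By \eqref{4.1} and \eqref{6.1},
\[
R^{-zj-k/6}\le\Lambda\le R^{1-zj},\qquad (1+\Delta)l\ge 2zj-1-\Delta.
\]
Apply Lemma \ref{lemma5.2} with $\eps=\min\{1,\delta\}$. The first term on its right hand side is $O(R^{(\Delta-\tau z+\delta)j+C+2})$. The second is $O(R^\omega)$, where
\begin{align*}
\omega&=1-l+(2-\tau)zj+k/3+(\Delta+\delta)(j-l)+C\\
&\le(\Delta-\tau z+\delta)j+C+2+k/3+\Delta.
\end{align*}
By the inductive hypothesis, the third is $O(R^{\delta+(\Delta'+\delta)(j-1)+C'})$. All three are within the bound \eqref{6.2}.
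\end{proof}

\begin{lemma}\label{lemma6.2}
Let $6\le k\le 10$, and let $s_0(k)$ be as in Table \ref{tab2}. Then $0$ is attainable for $s_0(k)$.
\end{lemma}

\begin{proof}
Consider first $k=8$. By \eqref{2.5} and Lemma \ref{lemma2.1}, the exponent $0.6562$ is attainable for $24$. Here $2z(\Delta)=3(1+\Delta)/(22+6\Delta)$, and
\begin{align*}
2z(0.6562)&>0.19156,& 2z(0.4647)&>0.17726,\\
2z(0.2875)&>0.16280,& 2z(0.1247)&>0.14832.
\end{align*}
Three applications of Lemma \ref{lemma6.1} with $\tau=2$ show that $0.4647$, $0.2875$ and $0.1247$ are attainable for $26$, $28$ and $30$, respectively. Since $1.69\times 0.07416>0.1247$, a fourth application, with $\tau=1.69$, shows that $0$ is attainable for $31.69$.

The other cases are recorded in Table \ref{tab2}. Each row begins with the exponent \eqref{2.5}, attainable for the order $t$ shown. Every later exponent is $\Delta-2z(\Delta)$ rounded up, where $\Delta$ is its predecessor. If the last exponent $\Delta$ belongs to the order $t'$, then $\Delta/z(\Delta)\le s_0(k)-t'\le 2$, and Lemma \ref{lemma6.1} applies once more.
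\end{proof}

\begin{table}[h]
\begin{center}\footnotesize
\begin{tabular}{cccccccccc}
\toprule
$k$ & $t$ & $\Delta_t$ & $\Delta_{t+2}$ & $\Delta_{t+4}$ & $\Delta_{t+6}$ & $\Delta_{t+8}$ & $\Delta_{t+10}$ & $\Delta_{t+12}$ & $s_0(k)$\\
\midrule
$6$ & $14$ & $0.8516$ & $0.6113$ & $0.3883$ & $0.1835$ & & & & $21.98$\\
$7$ & $18$ & $0.8470$ & $0.6261$ & $0.4208$ & $0.2316$ & $0.0589$ & & & $26.76$\\
$8$ & $24$ & $0.6562$ & $0.4647$ & $0.2875$ & $0.1247$ & & & & $31.69$\\
$9$ & $26$ & $0.8960$ & $0.7024$ & $0.5214$ & $0.3532$ & $0.1978$ & $0.0552$ & & $36.85$\\
$10$ & $30$ & $0.9304$ & $0.7471$ & $0.5752$ & $0.4148$ & $0.2659$ & $0.1283$ & $0.0019$ & $42.04$\\
\bottomrule
\end{tabular}\\[6pt]
\end{center}
\caption{Attainable exponents.}\label{tab2}
\end{table}

\section{The circle method}
From now on let $J\ge 2$ and $S=\{1,\ldots,J\}$, and write
\[
P=R^{J+1},\qquad F(\alpha)=f_S(\alpha).
\]
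Less than one variable separates $s_0(k)$ from $s(k)$, so we draw all the variables in \eqref{1.1} from $\calA_S$. We therefore need pointwise bounds for $F$ whose exponents do not depend on $J$. Standard bilinear arguments provide these (compare \cite{Har,KW}), and we include the details.

Let $\mathfrak M(Q)$ be the set of $\alpha\in\mathbb R/\mathbb Z$ for which $|q\alpha-a|\le QP^{-k}$ with some coprime integers $a$ and $q$ satisfying $1\le q\le Q$. Put $\mathfrak M=\mathfrak M(P^{1/10})$, and let $\mathfrak m$ be its complement.

Choose $U\subset S$ with $|U|=\lceil J/2\rceil$, and put
\[
M=2^{J^2}R^{|U|},\qquad N=2^{J^2}R^{J+1-|U|},\qquad g(\gamma)=\sum_{1\le u\le M}e(\gamma u^k).
\]
Then $\calM_U\subset[1,M]$ and $\calA_{S\setminus U}\subset[1,N]$. Also $M,N\ge P^{1/3}$ and $P\le MN\ll P$. For a natural number $w$, let $\varrho_w(h)$ be the number of solutions of
\[
h=\sum_{i=1}^w(v_i^k-v_{w+i}^k)\qquad(1\le v_1,\ldots,v_{2w}\le N).
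\]
Apply H\"older's inequality to \eqref{2.2}, extend the outer sum to all $u\le M$, and expand. In view of \eqref{2.1}, this gives
\begin{equation}\label{7.1}
|F(\alpha)|^{2w}\ll P^\eps M^{-1}N^{-2w}\sum_h\varrho_w(h)|g(h\alpha)|.
\end{equation}

\begin{lemma}\label{lemma7.1}
There is a number $\sigma>0$, depending only on $k$, such that $F(\alpha)\ll P^{-\sigma}$ for all $\alpha\in\mathfrak m$.
\end{lemma}

\begin{proof}
Take $w=2^{k-1}$. Hua's lemma \cite[Lemma 2.5]{hlm} gives $\varrho_w(h)\ll N^{2w-k+\eps}$, and $\varrho_w(h)=0$ unless $|h|\le wN^k$. Weyl differencing, as in the proof of \cite[Lemma 2.4]{hlm}, gives
\[
|g(\gamma)|^w\ll M^{w-1}+M^{w-k+\eps}\sum_{1\le y\le k!M^{k-1}}\min\{M,\|y\gamma\|^{-1}\},
\]
where $\|\cdot\|$ now denotes the distance to the nearest integer. Raise \eqref{7.1} to the power $w$, use H\"older's inequality, and collect the terms with $|h|y=x$ by means of the divisor bound. We find that
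\[
|F(\alpha)|^{2w^2}\ll P^\eps\Bigl(N^{-k}+M^{-1}+P^{-k}\sum_{1\le x\ll P^k/M}\min\{M,\|x\alpha\|^{-1}\}\Bigr).
\]
By Dirichlet's theorem there are coprime $a$ and $q$ with $q\le P^{k-1/10}$ and $|q\alpha-a|\le P^{1/10-k}$. As $\alpha\in\mathfrak m$, we have $q>P^{1/10}$. By \cite[Lemma 2.2]{hlm}, the right hand side above is
\[
\ll P^\eps(N^{-k}+M^{-1}+q^{-1}+qP^{-k})\ll P^{\eps-1/10}.
\]
Thus $\sigma=1/(22w^2)$ will do.
\end{proof}

Let $\kappa$ be the multiplicative function with $\kappa(p^h)=p^{-\max\{1/2,\,h/k\}}$ for $h\ge 1$. Then
\begin{equation}\label{7.2}
q^{-1}\le\kappa(q)\le q^{-1/k},\qquad \kappa(q_1)\kappa(q_2)\le\kappa(q_1q_2).
\end{equation}
By \cite[Lemmata 4.3 and 4.4, Theorem 4.2]{hlm} and multiplicativity, the sum $S(q,a)=\sum_{x=1}^qe(ax^k/q)$ satisfies $S(q,a)\ll q^{1+\eps}\kappa(q)$ when $(a,q)=1$.

\begin{lemma}\label{lemma7.2}
Let $\alpha=a/q+\beta$, where $(a,q)=1$ and $q(1+P^k|\beta|)\le 2P^{1/10}$. Then
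\[
F(\alpha)\ll P^\eps\kappa(q)^{1/2}(1+P^k|\beta|)^{-1/(2k)}.
\]
\end{lemma}

\begin{proof}
Write $H=1+P^k|\beta|$, and use \eqref{7.1} with $w=1$. Let $h=v_1^k-v_2^k$. Sorting $u$ into classes modulo $q$ and summing by parts, we have
\begin{align*}
g(h\alpha)&=q^{-1}S(q,ah)\int_0^Me(\beta hu^k)\dd u+O(qH)\\
&\ll P^\eps M\kappa\bigl(q/(q,h)\bigr)(1+M^k|\beta h|)^{-1/k}+qH.
\end{align*}
Since $|h|\ge|v_1-v_2|^k$ and $MN\ge P$, we also have
\[
1+M^k|\beta h|\ge H(|v_1-v_2|/N)^k.
\]
Let $d\mid q$. For fixed $v_2$, the sum of $(1+M^k|\beta h|)^{-1/k}$ over the $v_1$ in one class modulo $d$ is therefore
\[
\ll 1+(N/d)H^{-1/k}\log P\ll P^\eps(N/d)H^{-1/k}.
\]
Let $\nu(d)$ be the number of solutions of $v_1^k\equiv v_2^k\mmod d$. By orthogonality and \eqref{7.2},
\[
\frac{\nu(d)}{d^2}=\frac1{d^3}\sum_{b=1}^d|S(d,b)|^2\ll d^\eps\sum_{c\mid d}\frac cd\,\kappa(c)^2\ll d^{2\eps}\kappa(d).
\]
We sort the pairs $(v_1,v_2)$ according to $d=(q,h)$, and conclude that
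\[
|F(\alpha)|^2\ll P^\eps\Bigl(H^{-1/k}\sum_{d\mid q}\kappa(q/d)\kappa(d)+qH/M\Bigr).
\]
Since $qH/M\ll(qH)^{-1}$, the lemma follows from \eqref{7.2}.
\end{proof}

Given a large natural number $n$, we now take $R=\lceil n^{1/(k(J+1))}\rceil$, so that $n\le P^k\ll n$. Put $Q=R^{1/10}$. Let $\mathfrak N$ be the union of the disjoint arcs $|\alpha-a/q|\le QP^{-k}$, with $1\le a\le q\le Q$ and $(a,q)=1$. For a natural number $s$, the singular series of Waring's problem is
\[
\mathfrak S(n)=\sum_{q=1}^\infty\sum_{\substack{a=1\\ (a,q)=1}}^q\bigl(q^{-1}S(q,a)\bigr)^se(-an/q).
\]
It converges absolutely, and uniformly in $n$, when $s\ge 2k+1$. By \cite[Theorem 4.6]{hlm}, one has $\mathfrak S(n)\gg 1$ for all $n$, provided that $s\ge 4k$ when $k$ is a power of $2$, and $s\ge 3k/2$ otherwise.

\begin{lemma}\label{lemma7.3}
Let $s\ge 2k+6$ be an integer, and suppose that $s\ge 4k$ if $k$ is a power of $2$. Then
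\[
\int_{\mathfrak N}F(\alpha)^se(-n\alpha)\dd\alpha\gg P^{-k}\quad\text{and}\quad\int_{\mathfrak M\setminus\mathfrak N}|F(\alpha)|^s\dd\alpha=o(P^{-k}).
\]
\end{lemma}

\begin{proof}
Let $\alpha=a/q+\beta\in\mathfrak N$. Every $m\in\calM_S$ is coprime to $q$, and so $S(q,am^k)=S(q,a)$. Summing over $y\le R$ for each $m$, we obtain
\[
F(\alpha)=q^{-1}S(q,a)I(\beta)+O(Q^2/R),
\]
where
\[
I(\beta)=\Av_{m\in\calM_S}\int_0^1e\bigl(\beta(mRu)^k\bigr)\dd u\ll(1+P^k|\beta|)^{-1/k}.
\]
The measure of $\mathfrak N$ is $O(Q^3P^{-k})$. On completing the series and the integral, it follows that
\[
\int_{\mathfrak N}F(\alpha)^se(-n\alpha)\dd\alpha=\mathfrak S(n)\int_{-\infty}^\infty I(\beta)^se(-n\beta)\dd\beta+o(P^{-k}).
\]
By Fourier inversion, the last integral is the mean over $m_1,\ldots,m_s\in\calM_S$ of the density at $n$ of $\sum_i(m_iRu_i)^k$, where the $u_i$ are independent and uniform on $[0,1]$. Since $(m_iR)^k>P^k\ge n$, the constraints $u_i\le 1$ play no part. The density is thus
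\[
\frac{\Gamma(1+1/k)^s}{\Gamma(s/k)}\,n^{s/k-1}\prod_{i=1}^s(m_iR)^{-1}\gg P^{-k}.
\]
This proves the first assertion.

On $\mathfrak M\setminus\mathfrak N$ one has $q(1+P^k|\beta|)>Q$. There $F(\alpha)\ll P^\eps Q^{-1/(2k)}$, by Lemma \ref{lemma7.2} and \eqref{7.2}. Use this bound for one factor, and Lemma \ref{lemma7.2} for the others. With $t=(s-1)/2$, we obtain
\[
\int_{\mathfrak M\setminus\mathfrak N}|F|^s\dd\alpha\ll P^{\eps-k}Q^{-1/(2k)}\sum_{q=1}^\infty q\kappa(q)^t\int_0^\infty(1+\xi)^{-t/k}\dd\xi.
\]
Here $t>k+2$, so the integral converges. So does the series, because $q\kappa(q)^t\le\kappa(q)^{t-k}$ and $\sum_{h\ge 1}\kappa(p^h)^{t-k}\ll p^{-(t-k)/2}$. As $Q$ is a fixed power of $P$ and $\eps$ is arbitrary, the second assertion follows.
\end{proof}

\section{The theorems}
The preceding section reduces Waring's problem to a statement about attainable exponents.

\begin{theorem}\label{thm8.1}
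Let $k\ge 6$, and suppose that $0$ is attainable for $s_0$. Let $s$ be an integer with $s>s_0$ and $s\ge 2k+6$, and suppose that $s\ge 4k$ if $k$ is a power of $2$. Then every sufficiently large natural number is the sum of $s$ positive $k$-th powers.
\end{theorem}

\begin{proof}
Let $\sigma$ be as in Lemma \ref{lemma7.1}, and put $\delta=\sigma(s-s_0)/4$. Choose $C$ so that \eqref{2.3} holds with $t=s_0$ and $\Delta=0$. Neither $\delta$ nor $C$ depends on $J$, so we may fix $J\ge 2$ with $\delta J\ge C+k$. Then
\[
\int_0^1|F(\alpha)|^{s_0}\dd\alpha\ll R^{-kJ+\delta J+C}\le P^{-k+2\delta}.
\]
By Lemma \ref{lemma7.1}, therefore,
\[
\int_{\mathfrak m}|F(\alpha)|^s\dd\alpha\ll P^{-\sigma(s-s_0)}P^{-k+2\delta}=P^{-k-2\delta}.
\]
The complement of $\mathfrak N$ lies in $\mathfrak m\cup(\mathfrak M\setminus\mathfrak N)$. Lemma \ref{lemma7.3} now shows that, for large $n$,
\[
\int_0^1F(\alpha)^se(-n\alpha)\dd\alpha\gg P^{-k}.
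\]
By orthogonality, this integral is $|\calA_S|^{-s}$ times the number of solutions of \eqref{1.1} with all $x_i\in\calA_S$. Hence a solution exists.
\end{proof}

\begin{proof}[The proof of Theorems {\rm\ref{thm1.1}} and {\rm\ref{thm1.2}}]
Let $6\le k\le 10$. By Lemma \ref{lemma6.2}, the exponent $0$ is attainable for $s_0(k)$. Tables \ref{tab1} and \ref{tab2} show that $s(k)>s_0(k)$ and $s(k)\ge 2k+6$. The only power of $2$ in this range is $k=8$, and there $s(k)=32=4k$. Theorem \ref{thm8.1} thus applies with $s=s(k)$, and Theorem \ref{thm1.2} follows.

In particular $G(8)\le 32$. We saw in the introduction that no odd multiple of $32$ is a sum of fewer than $32$ eighth powers. Hence $G(8)=32$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BW} J. Br\"udern and T. D. Wooley, \emph{Partitio Numerorum: sums of a prime and a number of $k$-th powers}, arXiv preprint, November 2022.

\bibitem{BW2} J. Br\"udern and T. D. Wooley, \emph{On Waring's problem for larger powers}, J. Reine Angew. Math. \textbf{805} (2023), 115--142.

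\bibitem{CD} S. Chow and R. Dietmann, \emph{A linear bound in Waring's problem}, arXiv:2611.29821.

\bibitem{Dav} H. Davenport, \emph{On Waring's problem for fourth powers}, Ann. of Math. (2) \textbf{40} (1939), 731--747.

\bibitem{Da} M. Davidson, \emph{Linear bounds and restricted moments in Waring's problem}, arXiv:2611.38306.

\bibitem{DW} M. Davidson and T. D. Wooley, \emph{Efficient differencing and linear bounds in the Waring--Siegel problem}, arXiv:2611.38310, revised 9 December 2026 (earlier version by M. Davidson alone).

\bibitem{HL} G. H. Hardy and J. E. Littlewood, \emph{Some problems of `Partitio Numerorum' IV: The singular series in Waring's problem and the value of the number $G(k)$}, Math. Z. \textbf{12} (1922), 161--188.

\bibitem{Har} G. Harman, \emph{Trigonometric sums over primes I}, Mathematika \textbf{28} (1981), 249--254.

\bibitem{HB} D. R. Heath-Brown, \emph{Hybrid bounds for Dirichlet $L$-functions}, Invent. Math. \textbf{47} (1978), 149--170.

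\bibitem{KW} K. Kawada and T. D. Wooley, \emph{On the Waring--Goldbach problem for fourth and fifth powers}, Proc. London Math. Soc. (3) \textbf{83} (2001), 1--50.

\bibitem{Mo} H. L. Montgomery, \emph{Topics in multiplicative number theory}, Lecture Notes in Mathematics 227, Springer, Berlin, 1971.

\bibitem{V89} R. C. Vaughan, \emph{A new iterative method in Waring's problem}, Acta Math. \textbf{162} (1989), 1--71.

\bibitem{hlm} R. C. Vaughan, \emph{The Hardy--Littlewood method}, 2nd edition, Cambridge University Press, Cambridge, 1997.

\bibitem{VW1} R. C. Vaughan and T. D. Wooley, \emph{Further improvements in Waring's problem}, Acta Math. \textbf{174} (1995), 147--240.

\bibitem{VW2} R. C. Vaughan and T. D. Wooley, \emph{Further improvements in Waring's problem, II: sixth powers}, Duke Math. J. \textbf{76} (1994), 683--710.

\bibitem{VW3} R. C. Vaughan and T. D. Wooley, \emph{Further improvements in Waring's problem, III: eighth powers}, Philos. Trans. Roy. Soc. London Ser. A \textbf{345} (1993), 385--396.

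\bibitem{VW4} R. C. Vaughan and T. D. Wooley, \emph{Further improvements in Waring's problem, IV: higher powers}, Acta Arith. \textbf{94} (2000), 203--285.

\bibitem{Weil} A. Weil, \emph{On some exponential sums}, Proc. Nat. Acad. Sci. U.S.A. \textbf{34} (1948), 204--207.

\bibitem{W92} T. D. Wooley, \emph{Large improvements in Waring's problem}, Ann. of Math. (2) \textbf{135} (1992), 131--164.

\bibitem{W16} T. D. Wooley, \emph{On Waring's problem for intermediate powers}, Acta Arith. \textbf{176} (2016), 241--247.

\end{thebibliography}
\end{document}
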